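\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\Qab}{\Q^{\rm ab}}
\newcommand{\dab}{\deg_{\rm ab}}
\newcommand{\dens}{\overline{\rm dens}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\Avg}{Avg}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}

\title[Hecke fields and class group twists]{Large Hecke fields and simultaneous non-vanishing of class group twists of modular $L$-functions}
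\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a holomorphic newform whose Fourier coefficients generate an extension of degree $R$ of $\Qab$. Let $K$ run over the imaginary quadratic fields of odd discriminant, prime to the level, over which $f$ has root number $+1$, and let $\chi$ run over their class group characters. We prove that the pairs $(K,\chi)$ with $L(\frac12,f\times\theta_\chi)=0$ have upper density $O(1/R)$, with an absolute constant. In weight $2$ the same holds for the central derivative when the root number is $-1$. So arbitrarily many forms, if their Hecke fields are large enough, have simultaneously non-vanishing twists by a proportion of all class group characters that is as close to $1$ as desired. The main tool is a large sieve inequality for binary quadratic forms that remains sharp past the square root of the conductor.
\end{abstract}

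\maketitle

\section{Introduction}

Throughout, $d\equiv3\pmod 4$ denotes a positive squarefree integer and $K=\Q(\sqrt{-d})$. We write $h_K$ for the class number and put $\eta_d=\left(\frac{-d}{\cdot}\right)$. A character $\chi$ of the class group $\Cl_K$ gives a modular form $\theta_\chi$ of weight one, with Hecke eigenvalues
$$\lambda_\chi(n)=\sum_{N\mathfrak a=n}\chi(\mathfrak a).$$
By a \emph{newform} we mean a holomorphic cuspidal newform of even weight and trivial nebentypus. If $f$ is a newform of level $N$ and $(d,N)=1$, then $L(s,f\times\theta_\chi)$ has root number $-\eta_d(N)$ for every $\chi$.

One expects that for almost all pairs $(d,\chi)$ the order of vanishing at $s=\frac12$ is the least that the root number allows. There are $d^{1/2+o(1)}$ characters for each $d$. For suitable $f$ of weight $2$, Michel and Venkatesh \cite{MV} showed that at least $d^{1/2700-\epsilon}$ of them give a non-zero central value. Saha and Schmidt \cite{SS} considered two forms at once, under conditions on their weights, levels and Atkin--Lehner signs. They found one common good character for each of $\gg X^{5/8-\epsilon}$ values $d<X$, and noted that their method does not bound the number of such characters.

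Here we treat any number of forms, and nearly all characters. For a set $\cZ$ of pairs $(d,\chi)$, put
$$\dens(\cZ)=\limsup_{X\to\infty}\frac1X\sum_{d<X}\frac{|\{\chi:(d,\chi)\in\cZ\}|}{h_K}.$$
Let $\dab(f)$ be the degree over $\Qab$ of the field obtained by adjoining the Fourier coefficients of $f$ to $\Qab$.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ with the following property. Let $f_1,\dots,f_t$ be newforms of any weights and levels. Let $\cZ$ be the set of pairs $(d,\chi)$ such that
\begin{enumerate}
\item $d$ is prime to the levels, and each $L(s,f_i\times\theta_\chi)$ has root number $+1$;
\item $L(\frac12,f_i\times\theta_\chi)=0$ for at least one $i$.
\end{enumerate}
Then
$$\dens(\cZ)\le C\sum_{i=1}^t\frac1{\dab(f_i)}.$$
For any of the $f_i$ that have weight $2$, one may replace $+1$ by $-1$ in {\rm(1)} and $L$ by $L'$ in {\rm(2)}.
\end{theorem}

Suppose for example that the levels are all odd powers of one prime. The $d$ satisfying (1) then have density greater than $\frac1{20}$. So among these fields and all their class group characters, the $t$ central values are simultaneously non-zero for a proportion at least $1-20C\sum_i1/\dab(f_i)$. In Sect.~\ref{s:examples} we give, for every $t$, forms for which this is arbitrarily close to $1$.

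Theorem \ref{th:main} is deduced by Galois conjugation from the following result, which makes no assumption on Hecke fields.

\begin{theorem}\label{th:common}
Let $f_1,\dots,f_R$ be distinct newforms of level $N$. Let $\cZ$ be the set of pairs $(d,\chi)$ with $(d,N)=1$ such that all $R$ functions $L(s,f_i\times\theta_\chi)$ vanish to order at least $2$ at $s=\frac12$. Then $\dens(\cZ)\le C/R$, with $C$ absolute.
\end{theorem}

This has a consequence for Heegner points. Let $N$ be a prime such that $X_0(N)$ has genus $g>0$, and let $N$ split in $K$. By the Gross--Zagier formula \cite{GZ}, the $h_K$ conjugates of a Heegner point span a subgroup of $J_0(N)$ whose rank is the number of $\chi$ with $L'(\frac12,f\times\theta_\chi)\neq0$ for some $f$ of weight $2$ and level $N$. So the ratio of this rank to $h_K$ is $1-O(1/g)$ on average over $K$.

The proof of Theorem \ref{th:common} is a law of large numbers. After mollification, the central values attached to different forms are uncorrelated, and their variance is bounded by an absolute constant. The difficulty lies in the variance. The approximate functional equation has length about $d$, and the usual large sieve for binary forms stops being sharp at exactly that length. So any mollifier makes the sums too long.

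We overcome this in Sect.~\ref{s:forms}, whose main result is Theorem \ref{th:sieve}. For longer sums an off-diagonal main term appears. We do not evaluate it. We show that it depends only on the product of the two lengths, and that it grows more slowly than any power because the symmetric square $L$-function is entire. Positivity then forces it to be at most four times the diagonal term. In Sect.~\ref{s:moll} we construct the mollifier and prove Theorem \ref{th:common}. Theorem \ref{th:main} is proved in Sect.~\ref{s:galois}.

Our results fall short of the full expectation. Theorem \ref{th:main} does not give density zero for any single form, and it says nothing when $\dab(f)$ is small, for instance when $f$ has rational coefficients. It therefore does not contain the theorem of \cite{SS}. Almost all newforms of fixed weight and large prime level have Hecke fields of large degree over $\Q$ \cite{Se}. Conjectures of Maeda type predict the same over $\Qab$, but we do not know a proof.

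We close with some related work. For odd levels, the exponent $\frac58$ of \cite{SS} can be raised to $1$ by the results of J\"a\"asaari, Lester and Saha \cite{JLS}. Burungale and Tian \cite{BT} showed, for one form and in great generality, that the number of good characters tends to infinity with $d$. For the trivial character and elliptic curves, simultaneous non-vanishing follows from Goldfeld's conjecture, a proof of which is announced in \cite{OAI}. The mixed moment of quadratic twists of two forms remains open; see \cite{Li,WZ}.

The idea of spreading non-vanishing by Galois conjugation is due to Rohrlich \cite{Ro1,Ro2}; see also \cite{Va}. Those papers conjugate the character. Too little is known about the structure of $\Cl_K$ to do that here, so we conjugate the form. The mollifier is of Selberg's type; compare \cite{KMV}. Other borrowed arguments are credited where they occur.

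\section{Binary quadratic forms}\label{s:forms}

\subsection{Preliminaries}
In this section and the next, $f_1,\dots,f_R$ are as in Theorem \ref{th:common}, and $X\to\infty$. Implied constants may depend on these forms and on $\epsilon$. \emph{Exponents} written $O(1)$ are absolute, as are the positive constants $C$ and $\delta$, which may change from line to line.

Let $\lambda_i(n)$ be the normalized Hecke eigenvalues of $f_i$, taken to be $0$ at non-integers. We use Deligne's bound, Wilton's bound \cite[Thm.~5.3]{Iw}
\begin{equation}\label{wilton}
\sum_{n\le x}\lambda_i(n)e(n\alpha)\ll\sqrt x\log2x\qquad(\alpha\in\R),
\end{equation}
and the Hecke relation
\begin{equation}\label{hecke}
\lambda_i(mj)=\sum_{c\mid(m,j),\ (c,N)=1}\mu(c)\lambda_i(m/c)\lambda_i(j/c).
\end{equation}
Let $\lambda^*_\chi(n)$ be the sum of $\chi$ over the primitive ideals of norm $n$. Then
\begin{equation}\label{theta}
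\lambda_\chi(n)=\sum_{j^2\mid n}\lambda_\chi^*(n/j^2),\qquad
\lambda_\chi(m)\lambda_\chi(n)=\sum_{c\mid(m,n)}\eta_d(c)\lambda_\chi(mn/c^2).
\end{equation}

A \emph{sequence} is a function $a(n,D)$ that is finitely supported in $n\ge1$ and periodic in the integer $D$. Put
$$A_a(d,\chi)=\sum_na(n,d)\lambda^*_\chi(n),\qquad
\langle a,a'\rangle=\sum_n\Avg_{r,t\in\widehat\Z}\ (a\overline{a'})(n,4nt-r^2).$$
For sequences independent of $D$, the latter is the usual inner product. We write
$$\E=\frac1X\sum_{X<d\le2X}\frac1{h_K}\sum_\chi.$$

Fix a smooth function $\Phi\ge0$ supported in $[\frac12,3]$, with $\Phi\ge1$ on $[1,2]$, and put $\Phi_0=\frac12\int\Phi$. For a positive definite integral binary form $Q$ of discriminant $-D_Q$, not necessarily primitive, let $u_a(Q)=\sum_va(Q(v),D_Q)$. Here $v$ runs over the primitive vectors of $\Z^2$ up to sign. Define the positive semi-definite Hermitian form
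$$\cB(a,a')=\frac1X\sum_{Q\bmod\PSL_2(\Z)}\frac{\Phi(D_Q/X)}{|{\rm Stab}(Q)|}\,u_a(Q)\overline{u_{a'}(Q)}.$$
The correspondence between forms and ideals gives $A_a(d,\chi)=\sum_{D_Q=d}\chi(Q)u_a(Q)$. Parseval's identity and positivity therefore give
\begin{equation}\label{major}
\E|A_a|^2\le\cB(a,a).
\end{equation}

Write $\cB=\cB_0+\cB_1$, according as the two vectors $v,v'$ are equal or not. Move $v$ to $(1,0)$ and write $Q=[n,r,t]$, so that $D=D_Q=4nt-r^2$. Then
\begin{align}
\cB_0(a,a')&=\frac1X\sum_n\sum_{r\bmod2n}\sum_{t\in\Z}\Phi(D/X)\,(a\overline{a'})(n,D),\label{diag}\\
\cB_1(a,a')&=\frac1X\sum_{y\ge1}\ \sideset{}{^*}\sum_{u\bmod y}\ \sum_n\sum_{r,t\in\Z}\Phi(D/X)\,a(n,D)\overline{a'(m,D)},\label{off}
\end{align}
where $v'=(u,y)$ and $m=nu^2+ruy+ty^2$. With $x=2nu+ry$ we have $Dy^2=4nm-x^2$. Poisson summation in $x$ will produce the integrals
$$I_h(w)=\int_\R\Phi\Big(\frac{4w-x^2}{Xy^2}\Big)e\Big(-\frac{hx}{y^2}\Big)dx.$$
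These vanish unless $Xy^2\le8w$. The first factor of the integrand varies on the scale $Xy^2/\sqrt w$, and its support has measure $\ll Xy^2/\sqrt w$. For all $j\geq0$ we have
\begin{equation}\label{Ibounds}
I_h(w)\ll_j\frac{Xy^2}{\sqrt w}\Big(1+\frac{|h|X}{\sqrt w}\Big)^{-j},\qquad
w^jI_0^{(j)}(w)\ll_j\frac{Xy^2}{\sqrt w}.
\end{equation}
A change of variables also gives
\begin{equation}\label{Iformula}
I_h(w)=Xy^2\int_{X\tau y^2<4w}\Phi(\tau)\,\frac{\cos\big(2\pi h\sqrt{4w-X\tau y^2}/y^2\big)}{\sqrt{4w-X\tau y^2}}\,d\tau.
\end{equation}

\subsection{A large sieve inequality}
A \emph{block} of length $M\ge\frac12$, index $(i,\ell)$ and complexity $P$ is a sequence
$$\phi(D)\,n^{-1/2}\lambda_i(n/\ell)\,g(n/M).$$
Here $\ell$ is a positive integer, $|\phi|\le1$, $\phi$ has period at most $P$, and $g$ is smooth and supported in $[1,2]$, with $g^{(j)}\ll_jP^j$. The block is \emph{plain} if $\phi=1$. A sequence is \emph{$P$-admissible} if it is a linear combination of blocks of complexity $P$, and the absolute values of the coefficients have sum at most $P$.

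\begin{theorem}\label{th:sieve}
There is an absolute $\theta_0>0$ such that the following holds. Fix $0<\theta\le\theta_0$, put $P=X^\theta$, and let $a$ be $P$-admissible. Suppose that either
\begin{enumerate}
\item[(a)] every block of $a$ has $M\le X/P^{20}$, or
\item[(b)] every block of $a$ is plain, with $M\le XP$ and $\ell\le P^2X/M$.
\end{enumerate}
Then $\E|A_a|^2\le C\langle a,a\rangle+o(1)$.
\end{theorem}

Case (b) rests on the next proposition, which is proved in Sect.~\ref{s:offdiag}.

\begin{proposition}\label{p:asymp}
Let $2\le P\le X^\delta$. Let $a,a'$ be plain blocks of complexity $P$, with lengths $M,M'\in[X/P,XP]$ and with indices $\iota=(i,\ell)$, $\iota'=(i',\ell')$, where $\ell,\ell'\le P$. Then, up to errors $O(P^{O(1)}X^{-\delta})$,
\begin{align*}
\cB_0(a,a')&=\Phi_0\langle a,a'\rangle=\Delta_{\iota\iota'}\int g\Big(\frac nM\Big)\overline{g'\Big(\frac n{M'}\Big)}\frac{dn}n,\\
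\cB_1(a,a')&=\iint g\Big(\frac nM\Big)\overline{g'\Big(\frac m{M'}\Big)}\,\cJ_{\iota\iota'}\Big(\frac{\sqrt{nm}}X\Big)\frac{dn\,dm}{nm}.
\end{align*}
The number $\Delta_{\iota\iota'}$ and the continuous function $\cJ_{\iota\iota'}$ depend only on the indices. For every $\epsilon>0$ and all $H>0$, we have $\cJ_{\iota\iota'}(H)\ll_{\iota,\iota',\epsilon}H^\epsilon$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:sieve}]
By \eqref{major}, it is enough to bound $\cB(a,a)$.

\emph{Case} (a). Consider two blocks, of lengths $M,M'$ and with common period $q\le P^2$. In \eqref{diag}, apply Poisson summation to $t$ in each class modulo $q$. Since $nq\ll X/P^{18}$, this gives $\Phi_0$ times the inner product of the blocks, with a negligible error.

In \eqref{off}, fix $y$, $u$ and the class $(n_0,r_0,t_0)$ of $(n,r,t)$ modulo $q$. The pairs $(n,m)$ that occur are those with
$$n\equiv n_0\pmod q,\qquad m\equiv nu^2+y(r_0u+t_0y)\pmod{qy}.$$
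For each such pair, $x$ runs over one class modulo $qy^2$. This modulus is smaller than the scale $Xy^2/\sqrt{nm}$ by a factor $\gg P^{18}$. So the sum over $x$ is $I_0(nm)/qy^2$, with a negligible error.

Detect the two congruences by additive characters, and separate $n$ from $m$ in $I_0(nm)$ by Mellin inversion. By \eqref{wilton}, \eqref{Ibounds} and partial summation, the sum over $n,m,x$ is $\ll P^2(\log X)^2X/(q\sqrt{MM'})$. There are $q^3$ classes and $O(MM'/X)$ pairs $(y,u)$. Summing over the blocks, we get $\cB_1(a,a)\ll P^{-12}(\log X)^2$. This proves (a).

\emph{Case} (b). Use a smooth partition of unity to write $a=a_1+a_2$ with $|a_1|,|a_2|\le|a|$. We can arrange that (a) applies to $a_1$, and that Proposition \ref{p:asymp} applies to the blocks of $a_2$, with $P^{23}$ in place of $P$. It remains to treat $a_2$, which has the shape
\begin{equation}\label{shape}
n^{-1/2}\sum_{\iota=(i,\ell)}\lambda_i(n/\ell)\,G_\iota(n/X)
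\end{equation}
for a finite family $G=(G_\iota)$ of functions in $C_c^\infty(\R_{>0})$. For any two such families, put
\begin{align*}
\mathcal D(G,G')&=\sum_{\iota,\iota'}\Delta_{\iota\iota'}\int G_\iota(x)\overline{G'_{\iota'}(x)}\,\frac{dx}x,\\
\mathcal O(G,G')&=\sum_{\iota,\iota'}\iint G_\iota(x)\overline{G'_{\iota'}(x')}\,\cJ_{\iota\iota'}(\sqrt{xx'})\,\frac{dx\,dx'}{xx'}.
\end{align*}
If $\theta_0$ is small, the errors in Proposition \ref{p:asymp} contribute $o(1)$. So it suffices to prove that
\begin{equation}\label{dominate}
|\mathcal O(G,G)|\le4\,\mathcal D(G,G)\qquad\text{for every family }G.
\end{equation}

This statement does not involve $X$. Fix $G$ and let $X\to\infty$ in \eqref{shape}. Proposition \ref{p:asymp} shows that $\mathcal D$ and $\mathcal D+\mathcal O$ are limits of positive semi-definite Hermitian forms, so they are positive semi-definite.

Put $G^T(x)=G(x/T)$. Then $\mathcal D(G^T,G^T)=\mathcal D(G,G)$. Also $\mathcal O(G^T,G^{T'})=j(TT')$, where the function $j$ satisfies $j(T)\ll_{G,\epsilon}T^\epsilon$ for all $T>0$. Let $E>\mathcal D(G,G)$. Choose $T_0>1$ so large that $|j(T_0^{-2})|\le E$, and that $G^{TT_0}$ and $G^{1/T_0}$ have disjoint supports for all $T\ge1$. The Cauchy--Schwarz inequality for $\mathcal D+\mathcal O$, applied to these two families, gives
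$$|j(T)|^2\le2E\big(E+|j(T^2T_0^2)|\big)\qquad(T\ge1).$$
So if $|j(T)|>4E$, then $|j(T^2T_0^2)|/4E\ge(|j(T)|/4E)^2$.

Suppose that $|j(1)|>4E$. Iterating $n$ times gives
$$\big|j\big(T_0^{2^{n+1}-2}\big)\big|\ge4E\,\big(|j(1)|/4E\big)^{2^n},$$
which contradicts $j(T)\ll T^\epsilon$ for small $\epsilon$. Hence $|j(1)|\le4E$, and \eqref{dominate} follows. (This iteration is the multiple reflection argument familiar from reflection positivity \cite{GlJ}.)
\end{proof}

\subsection{Rational points on horocycles}
Put $\bn(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$ and $\ba(x)=\left(\begin{smallmatrix}x&\\&1\end{smallmatrix}\right)$. Let $\Psi$ be a smooth function on $\Gamma(q)\backslash\PSL_2(\R)$ with mean value $\Psi_0$. Let $\mathcal S(\Psi)$ be the supremum of its derivatives up to a large absolute order. Then, uniformly in $j\in\Z$ and $M\ge1$,
\begin{equation}\label{horo}
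\frac1q\int_0^q\Psi\big(\bn(x)\ba(1/M)\big)e(-jx/q)\,dx=\Psi_0\,1_{j=0}+O\big(q^{O(1)}\mathcal S(\Psi)M^{-\delta}\big).
\end{equation}
For $j=0$ this is the equidistribution of long closed horocycles. The exponent is uniform in $q$ by Selberg's bound for the spectral gap.

The case $j\ne0$ follows by the argument of Venkatesh \cite[Sect.~3]{Ve}. One may assume $\Psi_0=0$. The integral does not change when $\Psi$ is replaced by a suitably twisted average of its translates by $\bn(t)$, $0\le t\le T$. Apply the Cauchy--Schwarz inequality, and then the case $j=0$ to the absolute square of this average. The mean of that square is $\ll\mathcal S(\Psi)^2T^{-\delta}$, by the decay of matrix coefficients. Now take $T$ to be a small power of $M$.

Let $\pi=\otimes\pi_v$ be the representation of $\PGL_2(\A)$ attached to $f_i$, and let $v_p\in\pi_p$ be a newvector of norm $1$. Let $a$ be a plain block of index $(i,\ell)$. By the theory of the Kirillov model, there is a pure tensor $F\in\pi$ with
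\begin{equation}\label{kirillov}
F\big(\bn(x)_\infty\ba(1/M)_\infty\big)=\sum_na(n)e(nx).
\end{equation}
Its archimedean Kirillov function is $g$. Up to a global constant depending only on $i$, its finite components are $F_p=|\ell|_p^{1/2}\pi_p(\ba(1/\ell))v_p$. In particular $F$ is right invariant under $\ba(\widehat\Z^\times)$ and has level $N\ell$. We attach $F'$ to a second block $a'$ in the same way. Finally, put
$$\gamma(h,y,b)=\begin{pmatrix}h+by&-b^2\\y^2&h-by\end{pmatrix},\qquad\det\gamma(h,y,b)=h^2.$$

\begin{lemma}\label{l:equi}
Let $a,a'$ be plain blocks of complexity $Z\le X$. Suppose that $\ell,\ell'\le Z$, that $0<|h|\le Z$, and that $M,M',y^2\in[X/Z,XZ]$. For $b\in\Z$, put $\alpha=(h+by)/y^2$ and $\beta=(h-by)/y^2$. Then
\begin{multline*}
\Avg_{u\in(\Z/y^2\Z)^\times}\sum_{n,m}a(n)\overline{a'(m)}\,e(\alpha un+\beta\bar um)\\
=c(h,y,b)\frac{|h|}{y^2}\iint g\Big(\frac nM\Big)\overline{g'\Big(\frac m{M'}\Big)}J_{k-1}\Big(\frac{4\pi|h|\sqrt{nm}}{y^2}\Big)\frac{dn\,dm}{\sqrt{nm}}+O(Z^{O(1)}X^{-\delta}).
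\end{multline*}
Here $k$ is the weight of $f_i$, and $c(h,y,b)=0$ if $i\ne i'$. If $i=i'$, then
$$c(h,y,b)=c_i\prod_p\big\langle F_p,\pi_p(\gamma(h,y,b))F_p'\big\rangle$$
for a constant $c_i$.
\end{lemma}

\begin{proof}
Let $g_0=\bn(-\alpha)_{\rm fin}\,\ba(1/M)_\infty$. By \eqref{kirillov} and left invariance under $\bn(\Q)$, the left side equals
$$\int_{\widehat\Z^\times}F(\ba(u)g_0)\,\overline{F'\big(\ba(u^{-1})\bn(\beta)_{\rm fin}\ba(1/M')_\infty\big)}\,du.$$
Multiply the argument of $F'$ on the left by the rational matrix $w=\left(\begin{smallmatrix}0&-h^2/y^4\\1&0\end{smallmatrix}\right)$. In $\PGL_2$ we have $w\ba(u^{-1})=\ba(u)w$. So the argument becomes $\ba(u)g_0\gamma$, where
$$\gamma_{\rm fin}=\bn(\alpha)w\bn(\beta)=\gamma(h,y,b),\qquad
\gamma_\infty=\ba(h^2MM'/y^4)\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right).$$
We must therefore evaluate $\int\Psi(\ba(u)g_0)\,du$, where $\Psi(x)=F(x)\overline{F'(x\gamma)}$. This function is invariant under the principal congruence subgroup of level $q=N\ell\ell'h^2$. Its derivatives of order $j$ are $\ll_jZ^{O(j+1)}$. Indeed, $F$ and $F'$ are finite translates of cusp forms of fixed level, and the Lie algebra acts on the Kirillov model by differential operators.

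Fix the class $u_0$ of $u$ modulo $q$. The integrand then becomes $\Psi(\bn(\alpha u)_\infty\ba(1/M)_\infty\ba(u_0))$, where $u\equiv u_0\pmod q$ is now an integer prime to the denominator $c$ of $\alpha$. Note that $c\ge y^2/h^2$.Expand this function of $\alpha u$ in a Fourier series of period $q$. The frequencies $|j|>Z^{O(1)}X^{1+\epsilon}$ are negligible. By M\"obius inversion, the average of $e(j\alpha u/q)$ over $u$ is $\ll X^\epsilon(j,c)/c$. So by \eqref{horo}, the non-zero frequencies contribute $O(Z^{O(1)}X^{-\delta})$. With the same error, the zero frequency gives the mean of $\Psi$ on one connected component. Averaging over $u_0$ gives the mean of $\Psi$ on $\PGL_2(\Q)\backslash\PGL_2(\A)$.

This mean is zero if $i\ne i'$. If $i=i'$, it is a constant times a product of local matrix coefficients. In the Kirillov model of the discrete series of weight $k$, the Weyl element acts on $L^2(\R_{>0},dx/x)$ by the kernel $2\pi(-1)^{k/2}\sqrt{xx'}J_{k-1}(4\pi\sqrt{xx'})$; see \cite{CPS}. This gives the stated integral.
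\end{proof}

\subsection{The off-diagonal terms}\label{s:offdiag}
We now prove Proposition \ref{p:asymp}.

For $\cB_0$, apply Poisson summation to $t$ in \eqref{diag}. The frequency $j\neq0$ carries a Gauss sum of size $\ll\sqrt{n\,(j,n)}$. So the sum of $\Phi(D/X)$ over $r$ and $t$ is $\Phi_0X+O(n^{1/2+\epsilon})$. This gives the first equality. The second follows from \eqref{kirillov} and the case $j=0$ of \eqref{horo}.

We turn to $\cB_1$. In \eqref{off}, the triples $(n,m,x)$ that occur are exactly those with $m\equiv nu^2\pmod y$ and $x\equiv nu+m\bar u\pmod{y^2}$. Detect the first congruence by additive characters, and apply Poisson summation to $x$. This gives
\begin{equation}\label{poisson}
\cB_1(a,a')=\frac1X\sum_y\frac{\varphi(y)}{y^2}\sum_{h\in\Z}\ \Avg_{b\bmod y}\ \Avg_{u}\ \sum_{n,m}a(n)\overline{a'(m)}I_h(nm)\,e(\alpha un+\beta\bar um),
\end{equation}
with $u,\alpha,\beta$ as in Lemma \ref{l:equi}. Here $y\ll P\sqrt X$. By \eqref{Ibounds} we have $I_h\ll Py^2$, and we may assume $|h|\le PX^\epsilon$. Let $\kappa>0$ be a small absolute constant, and assume $P\le X^{\kappa/2}$.

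\emph{Step 1: $h=0$.} The number of $u\in(\Z/y\Z)^\times$ with $m\equiv nu^2\pmod y$ is zero unless $(n,y)=(m,y)$. If this common value is $c$, the number is
$$\frac{\varphi(y)}{\varphi(y/c)}\sum_{\psi\bmod y/c,\ \psi^2=1}\psi(nm/c^2).$$
The series $\sum_n\lambda_i(cn/\ell)\psi(n)n^{-s}$ differs by finitely many Euler factors from an entire $L$-function of conductor $\ll(y/c)^2$. By the convexity bound, it is $\ll X^{O(\epsilon)}(1+|s|)\,y/c$ on the line ${\rm Re}\,s=\epsilon$. Hence
$$\sum_na(cn)\psi(n)n^{it}\ll(P(1+|t|))^{O(1)}X^{O(\epsilon)}/c,$$
and likewise for $a'$. Separating the variables in $I_0$ by Mellin inversion, we find that $h=0$ contributes $O(P^{O(1)}X^{-1/3})$.

\emph{Step 2: $h\neq0$ and $y\le X^{1/2-\kappa}$.} By \eqref{Iformula}, we can write
$$I_h(w)=y^2\sum_\pm e(\pm2h\sqrt w/y^2)W_\pm(w),\qquad w^jW_\pm^{(j)}(w)\ll(PX^\epsilon)^{O(j+1)}.$$
Use a smooth partition of unity to split the range of $m/n$ into $O(\sqrt X/y)$ intervals of relative length $y/\sqrt X$. On the interval around $\xi$, write
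$$2\sqrt{nm}=n\sqrt\xi+\frac m{\sqrt\xi}-\frac{(\sqrt m-\sqrt{n\xi})^2}{\sqrt\xi}.$$
The first two terms give a linear phase. The rest of the weight is a smooth function of $n/M$ and $(m-\xi n)\sqrt X/(yM')$, with bounded support and with derivatives of order $j$ of size $(PX^\epsilon)^{O(j+1)}$. So its Fourier transform in $(n,m)$ has $L^1$-norm $\ll(PX^\epsilon)^{O(1)}$.

By \eqref{wilton}, the sum over $n,m$ in \eqref{poisson} is therefore $\ll(PX^\epsilon)^{O(1)}y\sqrt X$. So this range contributes $O(P^{O(1)}X^{-\kappa/2})$.

\emph{Step 3: $h\ne0$ and $y>X^{1/2-\kappa}$.} Separate the variables in $I_h(nm)$ by Mellin inversion, apply Lemma \ref{l:equi} with $Z=X^{O(\kappa)}$, and recombine. The errors contribute $O(X^{O(\kappa)-\delta})$, which is acceptable if $\kappa$ is small. If $i\ne i'$, the proof is complete, with $\cJ_{\iota\iota'}=0$.

Let $i=i'$. The function $c(h,y,b)$ is bounded, and periodic modulo $N\ell\ell'h^2$ in $y$ and in $b$. It is also periodic in $b$ modulo $y$, because $F$ and $F'$ are invariant under $\bn(\widehat\Z)$. Hence
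$$\sum_{y\le Y}\frac{\varphi(y)}y\Avg_bc(h,y,b)=\cC(h)Y+O(X^{O(\kappa)}\log2Y),$$
where $\cC(h)=c_i\prod_p\cC_p(h)$ and
\begin{equation}\label{Cp}
\cC_p(h)=\int_{\Z_p^2}\Big(1-\frac{1_{p\mid y}}p\Big)\big\langle F_p,\pi_p(\gamma(h,y,b))F'_p\big\rangle\,dy\,db.
\end{equation}
For $u\in\Z_p^\times$, conjugation by $\ba(u)$ takes $\gamma(h,y,b)$ to $\gamma(uh,y,ub)$ in $\PGL_2$. So $\cC_p(h)$ depends only on $|h|_p$.

By partial summation, we may replace the sum over $y$ by an integral. We may extend this integral to all $y>0$, with the same error as in Step 2, because $J_{k-1}(x)\ll x^{-1/2}$. Now insert \eqref{Iformula} and substitute $y^2=4nmt/X\tau$. The result is the asserted formula, with
\begin{gather*}
\cJ_{\iota\iota'}(H)=\sum_{h\ge1}h\,\cC(h)\,\Omega(h/H),\\
\Omega(\xi)=\frac12\int\Phi(\tau)\int_0^1\frac{\cos(\pi\xi\tau\sqrt{1-t}/t)}{\sqrt{1-t}}\,J_{k-1}\Big(\frac{\pi\xi\tau}t\Big)\frac{dt}t\,d\tau.
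\end{gather*}
Since $J_{k-1}(x)\ll\min(x,x^{-1/2})$, the function $\Omega$ is bounded. By \eqref{Ibounds} it decays rapidly at infinity, which justifies restoring the terms with $h>PX^\epsilon$. The functions $(\xi\frac d{d\xi})^j\Omega$ have the same form as $\Omega$, with $\Phi$ replaced by other test functions. So the Mellin transform $\widetilde\Omega(s)$ is holomorphic for ${\rm Re}\,s>0$ and decays rapidly in vertical strips there.

\emph{Step 4: the growth of $\cJ_{\iota\iota'}$.} Suppose that $(b,y)$ is $p^a$ times a primitive vector of $\Z_p^2$. Then the image of $\gamma(p^j,y,b)$ in $\PGL_2(\Q_p)$ is conjugate under $\PGL_2(\Z_p)$ to $\bn(p^{2a-j})$. So it lies in the double coset of $\ba(p^{2m})$, where $m=\max(j-2a,0)$.

Since $\pi_p$ is tempered, the matrix coefficient in \eqref{Cp} is $\ll_{\iota,\iota'}(m+1)p^{-m}$; see \cite{CHH}. The pairs $(b,y)$ with a given $a$ have measure at most $p^{-2a}$. Thus $p^j\cC_p(p^j)\ll_{\iota,\iota'}(j+1)^2$. So for every $p$, the series
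$$Z_p(s)=\sum_{j\ge0}\cC_p(p^j)p^{j(1-s)}$$
converges absolutely for ${\rm Re}\,s>0$.

If $p\nmid N\ell\ell'$, the matrix coefficient is the spherical function. It equals $1$ for $m=0$. For $m\ge1$ it equals
$$p^{-m}\,\frac{\lambda_i(p^{2m})-\lambda_i(p^{2m-2})/p}{1+1/p}.$$
It follows that $\cC_p(1)=1-p^{-2}$, and that for $j\ge1$
$$p^j\cC_p(p^j)=\sum_{0\le2a\le j}\lambda_i\big(p^{2(j-2a)}\big)+O(j^2/p).$$
The sum on the right is the coefficient of $p^{-js}$ in $L(s,\Sym^2f_i)$. So for ${\rm Re}\,s\ge\epsilon$ we have $Z_p(s)=L_p(s,\Sym^2f_i)(1+O(p^{-1-\epsilon}))$.

Therefore $\sum_h\cC(h)h^{1-s}$ is the product of $L(s,\Sym^2f_i)$ and a function that is holomorphic and bounded for ${\rm Re}\,s\ge\epsilon$. The function $L(s,\Sym^2f_i)$ is entire, with polynomial growth in vertical strips \cite{GJ}; this includes CM forms, because the nebentypus is trivial. Apply Mellin inversion and move the contour to ${\rm Re}\,s=\epsilon$. This gives $\cJ_{\iota\iota'}(H)\ll H^\epsilon$, and completes the proof of Proposition \ref{p:asymp}.\qed

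\section{Mollifiers}\label{s:moll}

\subsection{A zero detector}
Fix $\nu\in\{0,1\}$. From now on, $\E$ is restricted to the $d$ with $(d,N)=1$ and $-\eta_d(N)=(-1)^\nu$. Let $f$ be one of the $f_i$, with weight $k$ and eigenvalues $\lambda(n)$. Put
$$L(s)=L(\tfrac12+s,f\times\theta_\chi)=H(s)\tilde L(s),$$
where
$$H(s)=\sum_{(b,N)=1}\frac{\eta_d(b)}{b^{1+2s}},\qquad\tilde L(s)=\sum_n\frac{\lambda(n)\lambda_\chi(n)}{n^{1/2+s}}.$$
A subscript $p$ denotes an Euler factor. The function $L$ is entire, and by \cite[Ch.~IV]{GZ} it satisfies
\begin{equation}\label{FE}
L(-s)=(-1)^\nu d^{2s}\mathcal G(s)L(s),\qquad\mathcal G(s)=\Big(\frac N{4\pi^2}\Big)^{2s}\frac{\Gamma(\frac k2+s)^2}{\Gamma(\frac k2-s)^2}.
\end{equation}

Fix a small absolute constant $\vartheta>0$, and put
$$\cL=\log X,\qquad\Lambda=X^{\vartheta^2},\qquad B=X^\vartheta,\qquad Y=XB^{70}.$$
Fix even, smooth, non-negative functions $\rho,\psi$ supported in $[-1,1]$, with $\rho=1$ on $[-\frac12,\frac12]$ and $\int\psi=1$. Write $\hat\psi(z)=\int\psi(x)e^{zx}dx$, and put
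$$\rho_\ell=\mu(\ell)\,\rho\Big(\frac{\log\ell}{\log\Lambda}\Big),\qquad
\omega_b=\rho\Big(\frac{\log b}{\log B}\Big),\qquad
\mathcal K(s)=\frac{\hat\psi(s\log B)}{s\,(s\cL)^\nu}.$$

We define the mollified series by its coefficients, so that they do not involve $\eta_d$. Let $m_\ell(s)=\prod_{p\mid\ell}\big(H_p(s)^{-1}-L_p(s)^{-1}\big)$, and let $H^{(\ell)}$ be $H$ without its Euler factors at $p\mid\ell$. For ${\rm Re}\,s>0$, set
\begin{equation}\label{sieved}
S(s)=L(s)\sum_\ell\frac{\rho_\ell\,m_\ell(s)}{H^{(\ell)}(s)}.
\end{equation}
Comparing Euler factors shows that $S$ has the Dirichlet series
$$S(s)=\sum_n\frac{\lambda(n)\lambda_\chi(n)}{n^{1/2+s}}\sum_{\ell\mid n}\rho_\ell.$$
We also need the Dirichlet polynomials
$$\mathcal M(s)=\sum_\ell\rho_\ell\,m_\ell(s)\sum_{(b,\ell N)=1}\frac{\mu(b)\eta_d(b)\omega_b}{b^{1+2s}},\qquad
H^\flat(s)=\sum_{(b,N)=1}\frac{\eta_d(b)\omega_b}{b^{1+2s}}.$$
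With integrals over the line ${\rm Re}\,s=1/\cL$, and for $1\le\tau\le4$, define
\begin{align*}
U&=\frac1{2\pi i}\int S(s)Y^s\mathcal K(s)\,ds,\\
V(\tau)&=\frac1{2\pi i}\int\tilde L(s)H^\flat(s)\mathcal M(-s)\mathcal G(s)\Big(\frac{\tau X^2}Y\Big)^s\mathcal K(s)\,ds.
\end{align*}

\begin{lemma}\label{l:detect}
With $\cZ$ as in Theorem \ref{th:common}, we have $\E\,1_\cZ\,|U+V(d^2/X^2)|=o(1)$.
\end{lemma}

\begin{proof}
On $\cZ$, the function $L(s)\mathcal M(s)Y^s\mathcal K(s)$ is entire. Move the contour to ${\rm Re}\,s=-1/\cL$ and use \eqref{FE}. This gives
$$\int L(s)\Big(\mathcal M(s)Y^s+\mathcal M(-s)\mathcal G(s)(d^2/Y)^s\Big)\mathcal K(s)\,ds=0.$$
It remains to replace $L\mathcal M$ by $S$ in the first term, and $H$ by $H^\flat$ in the second. By the convexity bound and the decay of $\mathcal K$, we may assume $|s|\le X^\epsilon$.

We first claim that $\E|L(s)|^2\ll X^{O(\epsilon)}$. The approximate functional equation \cite[Thm.~5.3]{IK} reduces this to the same bound for the sums
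$$\sum_n\lambda(n)\lambda_\chi(n)n^{-1/2-it}g(n/M),\qquad M\le X^{1+O(\epsilon)},\quad|t|\le X^{O(\epsilon)}.$$
By \eqref{hecke} and \eqref{theta}, each of these is $A_a$ for a sequence as in Theorem \ref{th:sieve}(b), with $P=X^{O(\epsilon)}$ and $\langle a,a\rangle\ll X^\epsilon$. The claim follows.

Next, Heath-Brown's quadratic large sieve \cite[Cor.~2]{HB} implies that
$$\frac1X\sum_{d\le2X}\Big|\sum_{\sqrt B\le b\le X^4}\frac{\beta_b\,\eta_d(b)}b\Big|^2\ll X^{O(\epsilon)}B^{-1/2}\qquad\text{if }\beta_b\ll X^\epsilon.$$
Consider $H-H^\flat$ and $1-H^{(\ell)}\sum_{(b,\ell N)=1}\mu(b)\eta_d(b)\omega_bb^{-1-2s}$. Both are sums of this form, up to $O(1/X)$, once $H$ and $H^{(\ell)}$ are truncated at $X^3$. Also $1/H,1/H^{(\ell)}\ll\cL$ and $m_\ell(\pm s)\ll X^\epsilon$. By \eqref{sieved} and the Cauchy--Schwarz inequality, the two replacements cost $O(X^{O(\epsilon)}\Lambda B^{-1/4})=o(1)$ on average.
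\end{proof}

\begin{lemma}\label{l:admissible}
We have $U=A_{a^+}$ and $V(\tau)=A_{a^-}+O(X^{-10})$. Here $a^+$ satisfies condition {\rm(b)} of Theorem \ref{th:sieve} with $P=B^{72}$, and $a^-$ satisfies condition {\rm(a)} with $P=B^3$. The statement for $V(\tau)$ also holds for the derivative $V'(\tau)$.
\end{lemma}

\begin{proof}
The function $W(x)=\frac1{2\pi i}\int x^{-s}\mathcal K(s)\,ds$ vanishes for $x>B$, and $x^jW^{(j)}(x)\ll_j1$ for $x\ge X^{-2}$. By \eqref{theta},
$$a^+(n)=\sum_j\sum_{\ell\mid nj^2}\rho_\ell\,\frac{\lambda(nj^2)}{j\sqrt n}\,W\Big(\frac{nj^2}Y\Big).$$
For fixed $j$ and $\ell$, the condition on $n$ is $\ell_1\mid n$, where $\ell_1=\ell/(\ell,j)$. By \eqref{hecke}, the summand is a combination of the $\lambda(n/\ell_1c)$ with $c\mid\ell_1j$. A smooth partition of unity now gives plain blocks with $Mj^2\le YB$, and their coefficients have total size $\ll\Lambda X^\epsilon$. This proves the first claim.

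We turn to $V$. With $x=p^{-1/2-s}$, $T=\lambda_\chi(p)$ and $\eta=\eta_d(p)$, we have for $p\nmid N$
$$L_p(s)^{-1}=1-\lambda(p)Tx+\big(T^2+\eta\lambda(p)^2-2\eta\big)x^2-\eta\lambda(p)Tx^3+\eta^2x^4.$$
For $p\mid N$ it is $1-\lambda(p)Tx+\eta\lambda(p)^2x^2$. So $m_\ell(-s)$ is a combination of terms $c^s\lambda_\chi(l)$ with $c\mid\ell^4$ and $l\mid\ell^2$. The coefficients are polynomials in the $\eta_d(p)$ with $p\mid\ell$.

Expand $\tilde L$, $H^\flat$ and $\mathcal M$, and apply \eqref{theta} and \eqref{hecke} as before. Reading $\eta_D$ as a Kronecker symbol defines the coefficients for all $D\equiv0,3\pmod4$. We obtain blocks of period at most $8\Lambda B^2$, with coefficients of total size $\ll\Lambda^{O(1)}X^\epsilon$. Moving the contour to the right shows that the terms with $n>\Lambda^6B^4X^2/Y$ are negligible, and we discard them. The remaining lengths are less than $X/B^{60}$. Differentiation in $\tau$ only inserts a factor $s/\tau$.
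\end{proof}

\subsection{The diagonal terms}
Let $a_i^\pm$ be the sequences of Lemma \ref{l:admissible} for $f=f_i$ and $\tau=1$. Let $\mathbf 1$ be the indicator function of $n=1$. It is a plain block, and $A_{\mathbf 1}=1$.

\begin{lemma}\label{l:diag}
There are real constants $c_\pm,C_\pm$, independent of the forms, such that as $X\to\infty$
$$\langle a_i^\pm,\mathbf 1\rangle\to c_\pm,\qquad
\langle a_i^\pm,a_i^\pm\rangle\to C_\pm,\qquad
\langle a_i^\pm,a_{i'}^\pm\rangle\to c_\pm^2\quad(i\ne i').$$
Moreover $c_++c_-\ge2$. The norm of the sequence attached to $V'(\tau)$ tends to $0$, uniformly in $\tau$.
\end{lemma}

\begin{proof}
We follow the treatment of smooth sieve weights in \cite[App.~D]{GT}. There is a fixed Schwartz function $r$ with
$$\rho(x/\vartheta^2)=\int r(\xi)e^{-(10+i\xi)x}\,d\xi.$$
This expresses $\rho_\ell$ as an integral of $\mu(\ell)\ell^{-z}$, with $z=(10+i\xi)/\cL$. In the same way, express $\omega_b$ as an integral of $b^{-w}$ in $H^\flat$, and of $b^{-w'}$ in $\mathcal M$, where ${\rm Re}\,w={\rm Re}\,w'=10/\cL$.

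Then $U$ and $V(1)$ become integrals of Euler products $\prod_pE_p^\pm$. Apart from the factor $\mathcal G(s)$, the weights are fixed Schwartz functions of the imaginary parts of $s\cL,z\cL,w\cL,w'\cL$. The Euler factors are
\begin{align*}
E_p^+&=1+(1-p^{-z})\big(\tilde L_p(s)-1\big),\\
E_p^-&=\tilde L_p(s)\,H_p(s+\tfrac w2)\,\big(H_p(-s+\tfrac{w'}2)^{-1}-p^{-z}m_p(-s)\big).
\end{align*}
Treat $T=\lambda_\chi(p)$ as an indeterminate. By \eqref{theta}, $\lambda_\chi^*(p^m)$ is a monic polynomial of degree $m$ in $T$. So we can expand
$$E_p^\pm=\sum_{m\ge0}\alpha_p(m,\eta)\lambda^*_\chi(p^m),\qquad
\alpha_p(m,\eta)\ll(m+1)^{O(1)}p^{-m(1/2+1/\cL)}.$$
Up to the discarded terms, $a_i^\pm(n,D)$ is the integral of $\prod_p\alpha_p({\rm ord}_p\,n,\eta_D(p))$. The essential point is that \emph{when $s=z=w=w'=0$ we have $E_p^\pm=1$, for every $p$ and $\eta$.}

For $p\nmid N$, use $T^2=\lambda_\chi^*(p^2)+1+\eta$ to find
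\begin{align*}
\alpha_p(1,\eta)&=\frac{\lambda(p)}{\sqrt p}\big(p^{-s}-p^{-z\mp s}\big)+O(p^{-3/2}),\\
\alpha_p(0,\eta)&=1+\frac{\lambda(p^2)}p\big(p^{-2s}-p^{-z\mp2s}\big)+\frac{\lambda(p)^2}p\big(p^{-z\mp2s}-p^{-z-s\mp s}\big)+\frac{\eta\,\beta_p}p+O(p^{-3/2}),
\end{align*}
where $\beta_p\ll1$ does not depend on $\eta$. The same expansions hold when the variables lie in a small fixed neighbourhood of $0$, at the cost of a small power of $p$ in the error terms.

The inner product of two such multiplicative sequences is an Euler product, because the distribution of $\eta_{4nt-r^2}(p)$ depends only on ${\rm ord}_p\,n$. If $p\nmid2n$, this distribution has mean zero, so the term $\eta\beta_p/p$ drops out.

Let $s_1,z_1$ be the variables of the first sequence, and let $s_2,z_2$ be the complex conjugates of those of the second. Put $y_j=z_j\pm s_j$. The inner product then equals
\begin{equation}\label{zetas}
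\mathcal E\cdot\prod_{j=1,2}\frac{\zeta(1+z_j\pm2s_j)}{\zeta(1+y_j+s_j)}\cdot
\left(\frac{\zeta(1+s_1+s_2)\,\zeta(1+y_1+y_2)}{\zeta(1+s_1+y_2)\,\zeta(1+y_1+s_2)}\right)^{1_{i=i'}}.
\end{equation}
Here $\mathcal E$ is the product of an absolutely convergent Euler product and finitely many quotients $L(1+x)/L(1+x')$, where $x,x'$ are linear forms in the variables. The $L$-functions that occur are $L(s,\Sym^2f_i)$, $L(s,\Sym^2f_{i'})$ and, if $i\ne i'$, $L(s,f_i\times f_{i'})$. All are holomorphic and non-zero at $s=1$; see \cite{GJ,Sh}. So $\mathcal E$ is holomorphic near the origin. By the essential point above, $\mathcal E=1$ at the origin.

On the contours, \eqref{zetas} is $\ll\cL^{O(1)}$. So we may restrict all the variables to be $O(\cL^{-1/2})$. In that range $\mathcal E$ and $\mathcal G$ are $1+o(1)$, and $\zeta(1+x)\sim1/x$. By dominated convergence, the inner products tend to integrals that do not involve the forms. For $i\ne i'$ the integral factors, and it is the square of the limit of $\langle a_i^\pm,\mathbf 1\rangle$. For $V'(\tau)$, the extra factor $s$ makes the limit zero.

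It remains to compute $c_\pm$. Write $Y=X^y$ and $\sigma=s\cL$. Then
$$c_+=\frac1{2\pi i}\int_{(1)}e^{y\sigma}\hat\psi(\vartheta\sigma)\frac{d\sigma}{\sigma^{1+\nu}},\qquad
c_-=\frac1{2\pi i}\int_{(1)}e^{(2-y)\sigma}\hat\psi(\vartheta\sigma)\,\varrho(\sigma)\frac{d\sigma}{\sigma^{1+\nu}},$$
where
$$\varrho(\sigma)=\int r(\xi)\,\frac{10+i\xi}{10+i\xi-2\sigma}\,d\xi=1+2\sigma\int_0^\infty\rho(x/\vartheta^2)e^{2\sigma x}\,dx.$$
Move the contours to the left. The only pole is at $\sigma=0$. If $\nu=0$, we get $c_+=c_-=1$. If $\nu=1$, we get $c_+=y$ and $c_-=2-y+\varrho'(0)\ge2-y$.
\end{proof}

\subsection{Common zeros}
We can now prove Theorem \ref{th:common}. Let $\mathbf U$, $\mathbf V(\tau)$ and $\mathbf a^\pm$ be the averages of $U$, $V(\tau)$ and $a^\pm$ over the $R$ forms. By Lemma \ref{l:diag},
$$\langle\mathbf a^\pm-c_\pm\mathbf 1,\ \mathbf a^\pm-c_\pm\mathbf 1\rangle=\frac{C_\pm-c_\pm^2}R+o(1).$$
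We may assume $72\vartheta\le\theta_0$. Then Lemma \ref{l:admissible} and Theorem \ref{th:sieve} give
\begin{equation}\label{variance}
\E|\mathbf U-c_+|^2+\E|\mathbf V(1)-c_-|^2+\int_1^4\E|\mathbf V'(\tau)|^2\,d\tau\le\frac CR+o(1).
\end{equation}
By Lemma \ref{l:detect}, we have $|\mathbf U+\mathbf V(d^2/X^2)|\le1$ on $\cZ$, outside a set of $\E$-measure $o(1)$. Since $c_++c_-\ge2$, this inequality implies
$$|\mathbf U-c_+|+|\mathbf V(1)-c_-|+\int_1^4|\mathbf V'(\tau)|\,d\tau\ge1.$$
Chebyshev's inequality and \eqref{variance} now give $\E\,1_\cZ\le C/R+o(1)$. Summing over $\nu$ and over dyadic ranges of $d$ proves Theorem \ref{th:common}.\qed

\section{Hecke fields and $L$-values}\label{s:galois}

\subsection{Forms of large degree}\label{s:examples}
The number $\dab(f)$ is the number of distinct forms $f^\sigma$ with $\sigma\in{\rm Aut}(\C/\Qab)$. It equals the degree of the Hecke field when that field has no abelian subfield other than $\Q$. The following explicit examples use the Kummer-theoretic argument of \cite{Ro1}.

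\begin{lemma}
Let $p\equiv3\pmod4$ be a prime with $p>3$, and let $h$ be the class number of $E=\Q(\sqrt{-p})$. For every even $k\geq2$ with $(k-1,h)=1$, there is a newform $f$ of weight $k$ and level $p^3$ with $\dab(f)=h$.
\end{lemma}

\begin{proof}
Let $\xi$ be a Hecke character of $E$ with $\xi((\alpha))=\pm\alpha$, where the sign is the quadratic residue symbol of $\alpha$ modulo $\sqrt{-p}$. Let $\omega$ be a ring class character of conductor $p$. The theta series $f$ of $\xi^{k-1}\omega$ is a newform of weight $k$, level $p^3$ and trivial nebentypus. It determines $\xi^{k-1}\omega$ among the Hecke characters of $E$ with the same infinity type.

The map $\sigma\mapsto\xi^\sigma/\xi$ is a homomorphism from ${\rm Aut}(\C/\Qab)$ to the character group of $\Cl_E$. It suffices to show that it is onto. If it is not, there is a class $[\mathfrak a]$ of prime order $q$ with $\xi(\mathfrak a)\in\Qab$. The prime $q$ is odd, because $h$ is odd. The element $\xi(\mathfrak a)^q$ generates $\mathfrak a^q$, so it is not a $q$-th power in $E$. Since $E$ contains no primitive $q$-th root of unity, the extension $E(\xi(\mathfrak a))/E$ is not normal. This is a contradiction.
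\end{proof}

Since $h\to\infty$ with $p$, we obtain for each $t$ newforms $f_1,\dots,f_t$, of distinct weights and the same level $p^3$, with $\sum_i1/\dab(f_i)$ as small as we like.

\subsection{Simultaneous non-vanishing}
We finish by proving Theorem \ref{th:main}. Let $f$ be a newform of level $N$, let $(d,N)=1$, and let $\sigma\in{\rm Aut}(\C)$. We use two known facts.
\begin{itemize}
\item If $L(\frac12,f\times\theta_\chi)=0$, then $L(\frac12,f^\sigma\times\theta_{\chi^\sigma})=0$. This is a consequence of Shimura's algebraicity theorem \cite[Thm.~3]{Shi}.
\item If $f$ has weight $2$ and the root number is $-1$, the same holds with $L'$ in place of $L$. This is proved in \cite[Ch.~V, \S1]{GZ} when all primes dividing $N$ split in $K$. In general it follows in the same way from the formula of \cite{YZZ}.
\end{itemize}

Let $\sigma$ fix $\Qab$. Then $\chi^\sigma=\chi$ for every class group character of every $K$. The forms $f^\sigma$ obtained in this way are $\dab(f)$ distinct newforms of level $N$, so their twists all have the same root number.

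Suppose that the root number is $+1$ and $L(\frac12,f\times\theta_\chi)=0$, or that it is $-1$, the weight is $2$ and $L'(\frac12,f\times\theta_\chi)=0$. By the two facts and the functional equation, every $L(s,f^\sigma\times\theta_\chi)$ then vanishes to order at least $2$ at $s=\frac12$. By Theorem \ref{th:common}, such pairs $(d,\chi)$ have upper density at most $C/\dab(f)$. Summing over $f=f_1,\dots,f_t$ proves Theorem \ref{th:main}.\qed

\end{document}
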